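\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}_\tau}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\un}[1]{\langle\underline{#1}\rangle}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
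\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Chalker--Mehlig Formulas for Matrices with I.I.D.\ Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an $N\times N$ matrix with i.i.d.\ complex entries, and let $O_{ij}$ be the overlaps of its left and right eigenvectors. In 1998, Chalker and Mehlig found formulas for the mean diagonal and off-diagonal overlaps in the Gaussian case. We prove both formulas in the bulk of the spectrum whenever the entries have all moments and their real and imaginary parts are independent with bounded densities. The diagonal formula holds pointwise. The off-diagonal formula holds for smooth averages on all scales down to $N^{-1/2+\gamma}$, for any $\gamma>0$, and these averages concentrate around their mean. The proof is a cumulant expansion for resolvent chains, carried out below the level spacing, where the resolvents themselves are no longer deterministic. As an application, we find the covariance of the eigenvalue velocities under a random perturbation.
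\end{abstract}

\section{Introduction}

The eigenvalues of a non-normal matrix give only part of its spectral data, since its eigenvectors need not be orthogonal. Let $X\in\C^{N\times N}$ have simple eigenvalues $\sigma_1,\dots,\sigma_N$, with right and left eigenvectors normalized by $l_i^*r_j=\delta_{ij}$, and set $\Pi_i:=r_il_i^*$. The lack of orthogonality is measured by the \emph{overlaps}
\[
O_{ij}:=\Tr(\Pi_i\Pi_j^*)=(r_j^*r_i)(l_i^*l_j).
\]
The diagonal overlap $O_{ii}$ is the squared condition number of $\sigma_i$, and $O_{ij}$ describes how $\sigma_i$ and $\sigma_j$ move together under a perturbation. For the complex Ginibre ensemble, Chalker and Mehlig~\cite{CM1,CM2} found that, inside the unit disk and for $z\neq w$,
\begin{align}
\E\frac1N\sum_iO_{ii}\,\delta(z-\sigma_i)&\approx\frac N\pi(1-|z|^2),\label{eq-CM1}\\
\E\frac1N\sum_{i\neq j}O_{ij}\,\delta(z-\sigma_i)\delta(w-\sigma_j)&\approx-\frac1{\pi^2}\frac{1-z\overline w}{|z-w|^4}.\label{eq-CM2}
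\end{align}
The Gaussian case is now well understood, see~\cite{WS,BD,Fyodorov,ATTZ,CR}. These proofs use the exact law of the Schur decomposition. Non-rigorous diagrammatic calculations~\cite{CM2,JNNPZ,NT} use only the variance of the entries at leading order, which suggests that both formulas are universal.

\medskip
For general i.i.d.\ entries, the diagonal overlaps are known to be of order $N^{1+o(1)}$. The lower bound is due to Cipolloni, Erd\H{o}s, Henheik and Schr\"oder~\cite{CEHS}. The upper bound, in expectation and for entries with a bounded density, is due to Erd\H{o}s and Ji~\cite{EJ-Wegner}, see also~\cite{BKMS}. Osman~\cite{Osman} proved that the limiting distribution of $O_{ii}/N$ is universal. That distribution is heavy-tailed, and convergence in distribution does not give the mean in~\eqref{eq-CM1}.

\medskip
The off-diagonal formula poses a different difficulty. Cipolloni, Erd\H{o}s and Xu~\cite{CEX} proved the optimal bound $|O_{ij}|\leq N^{-1+o(1)}\sqrt{O_{ii}O_{jj}}\,|\sigma_i-\sigma_j|^{-2}$. At macroscopic distance, a single $O_{ij}$ is thus of order one, whereas its mean according to~\eqref{eq-CM2} is of order $1/N$. The formula therefore expresses a cancellation that bounds on $|O_{ij}|$ do not detect. Sums of $O_{ij}$ against functions that are analytic on a neighborhood of the spectrum are accessible by contour integration~\cite{EKR,EJ-CLT}, but such functions cannot localize inside the disk. Correlations of overlaps along the matrix Brownian motion were studied in~\cite{BCH}.

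\medskip
In this work, we prove~\eqref{eq-CM1} and~\eqref{eq-CM2} in the bulk for complex i.i.d.\ matrices with bounded densities. To our knowledge, neither formula was known for general non-Gaussian entries. No Gaussian component and no matching of third or fourth moments is assumed. We obtain~\eqref{eq-CM1} pointwise. We obtain~\eqref{eq-CM2} against test functions on any mesoscopic or macroscopic scale, and in $L^1$ rather than only in expectation.

\medskip
Our starting point is the scheme used by Reker~\cite{Reker} for the multi-point functional CLT for Wigner matrices, which builds on~\cite{CES-functCLT,CES-optimalLL}. There, a product of functions of the matrix is written as an integral of resolvent chains. Each chain is expressed through a renormalized (underlined) term and other chains, and its mean and covariance are found by a cumulant expansion whose errors are controlled by a priori bounds on longer chains. The overlaps require the true inverse $(X-z)^{-1}$, so we have to run this scheme \emph{below} the level spacing of the singular values of $X-z$. Two steps then change. First, the coefficients of the recursion are random to leading order. We use a combination of two recursions in which the random coefficient cancels, see~\eqref{eq-master}. Second, the third-order cumulant terms can no longer be handled by isotropic resummation. We control them by rotating the phase of one coordinate, which is a version of the unmatched index argument of Schnelli and Xu~\cite{SX}. Bounds of the type of our a priori estimates are known from~\cite{CEHS,CEX}. We derive the form we need from the single-resolvent local law, by self-improving inequalities in the manner of~\cite{CES-optimalLL}.

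\medskip
The paper is organized as follows. The rest of this section fixes the model and states the two results from the literature on which the proofs rest. Section~\ref{sect-main} contains the diagonal formula (Theorem~\ref{thm-diag}), the off-diagonal formula (Theorem~\ref{thm-off}) and an application. Section~\ref{sect-res} contains the corresponding statements for resolvents. The proofs are in Section~\ref{sect-proofs}, and two routine estimates are in the appendix.

\subsection{Notation and Conventions}

We write $\la A\ra:=N^{-1}\Tr A$ and $E_{ab}:=e_ae_b^*$. The operator norm is $\|\cdot\|$, and $\dx^2z$ is Lebesgue measure on $\C$. We fix $\tau\in(0,1/2)$ and set $\D:=\{z\in\C:|z|\leq1-\tau\}$. The constants $c,C>0$ may depend on all fixed parameters, but not on $N$, and $N$ is always large.

\begin{assumption}\label{as-iid}
The entries of $X\in\C^{N\times N}$ are independent copies of $N^{-1/2}\chi$, where the law of $\chi$ does not depend on $N$ and satisfies the following.
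\begin{itemize}
\item[(i)] $\E\chi=0$, $\E\chi^2=0$, $\E|\chi|^2=1$, and all moments of $\chi$ are finite.
\item[(ii)] $\Re\chi$ and $\Im\chi$ are independent and have bounded densities.
\end{itemize}
\end{assumption}

By (ii), the spectrum is almost surely simple. Set $Y_z:=X-z$. For $\eta>0$, the resolvent of the Hermitization is
\begin{equation}\label{eq-G}
G_z(\eta):=\begin{pmatrix}-\ri\eta&Y_z\\ Y_z^*&-\ri\eta\end{pmatrix}^{-1}=\begin{pmatrix}\ri Q_z&S_z^*\\ S_z&\ri P_z\end{pmatrix},
\end{equation}
where
\[
P_z:=\eta(Y_z^*Y_z+\eta^2)^{-1},\qquad Q_z:=\eta(Y_zY_z^*+\eta^2)^{-1},\qquad S_z:=(Y_z^*Y_z+\eta^2)^{-1}Y_z^*.
\]
We write $P_z(\eta)$ and so on when $\eta$ needs to be shown, and we set $S_z(0):=Y_z^{-1}$. Finally,
\[
\rho_z:=\la P_z\ra=\la Q_z\ra,\qquad \xi_z:=\la S_z\ra+\overline z.
\]

\subsection{Preliminaries: Local Law and Densities of Projections}

\begin{definition}[Stochastic domination]
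An event has \emph{overwhelming probability} if, for every $D>0$, its probability is at least $1-N^{-D}$ for large $N$. We write $Z\prec\Theta$ or $Z=\cO_\prec(\Theta)$ if, for every $\varepsilon>0$, we have $|Z|\leq N^\varepsilon\Theta$ with overwhelming probability, uniformly in the parameters involved. The notation is also used for deterministic $Z$.
\end{definition}

\begin{theorem}[Local law, {\cite[Thm.~5.2]{AEK}}]\label{thm-LL}
Let $X$ have independent centered entries with $\E|X_{ab}|^2=1/N$, and let every moment of $\sqrt NX_{ab}$ be bounded uniformly in $a,b,N$. Let $\varrho=\varrho(z,\eta)$ be the positive solution of $\varrho^{-1}=\eta+\varrho+|z|^2/(\eta+\varrho)$. For fixed $\zeta>0$, uniformly in $z\in\D$ and $N^{-1+\zeta}\leq\eta\leq1$,
\[
\max_{a,b}\big(|(P_z)_{ab}-\varrho\delta_{ab}|+|(Q_z)_{ab}-\varrho\delta_{ab}|\big)\prec(N\eta)^{-1/2}.
\]
\end{theorem}

In this range $\tau/2\leq\varrho\leq1$, because the equation gives $\tau\leq\varrho(\eta+\varrho)\leq1$.

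\begin{theorem}[{\cite[Thm.~1.1]{RV}}]\label{thm-RV}
Let $x\in\R^n$ have independent coordinates with densities bounded by $K$. The orthogonal projection of $x$ onto any $d$-dimensional subspace has a density bounded by $(CK)^d$, where $C$ is an absolute constant.
\end{theorem}

\section{Main Results}\label{sect-main}

\subsection{The Diagonal Overlaps}

\begin{theorem}[First Chalker--Mehlig formula]\label{thm-diag}
Let $X$ satisfy Assumption~\ref{as-iid}. The measure $\E\frac1N\sum_iO_{ii}\delta_{\sigma_i}$ has a density $\cO_1$ such that, uniformly in $z\in\D$,
\[
\cO_1(z)=\frac N\pi\big(1-|z|^2+\cO(N^{-1/25})\big).
\]
\end{theorem}

\subsection{The Off-Diagonal Overlaps}

The eigenvalue spacing is of order $N^{-1/2}$. We test the overlaps on a scale $\ell$ above it.

\begin{assumption}[Test functions]\label{as-test}
Fix $\gamma\in(0,1/2)$. Let $N^{-1/2+\gamma}\leq\ell\leq1$ and $z_0\in\C$. The function $\phi\in C_c^2(\C^2)$, which may depend on $N$, satisfies $|\partial_{\overline z}\partial_w\phi|\leq\ell^{-2}$ and is supported in
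\[
\big\{(z,w)\in\D^2:\ |z-z_0|\leq\ell,\ |w-z_0|\leq\ell,\ |z-w|\geq\tau\ell\big\}.
\]
\end{assumption}

Up to a constant factor, this covers every fixed function supported in the open disk and off the diagonal ($\ell=1$), as well as its rescalings around a bulk point.

\begin{theorem}[Second Chalker--Mehlig formula]\label{thm-off}
Under Assumptions~\ref{as-iid} and~\ref{as-test},
\begin{equation}\label{eq-off}
\E\bigg|\frac1N\sum_{i\neq j}\phi(\sigma_i,\sigma_j)O_{ij}+\frac1{\pi^2}\iint\phi(z,w)\frac{1-z\overline w}{|z-w|^4}\dx^2z\,\dx^2w\bigg|\leq C(N\ell^2)^{-1/50}.
\end{equation}
\end{theorem}

\begin{remark}
The integral in~\eqref{eq-off} is in general of order one on every scale. The sum has about $(N\ell^2)^2$ terms of natural size $\ell^{-2}$, so a termwise estimate would only give $N\ell^2$. We do not treat real matrices, the spectral edge, or off-diagonal overlaps at distance of order $N^{-1/2}$. The exponents in the error terms are not optimized.
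\end{remark}

\subsection{Application to Eigenvalue Velocities}

Let $\Gamma$ be a complex Ginibre matrix with entries of variance $1/N$, independent of $X$. The eigenvalues of $X+s\Gamma$ have velocities $\dot\sigma_i=\Tr(\Pi_i\Gamma)$ at $s=0$. Given $X$, they are jointly Gaussian with $\E[\dot\sigma_i\overline{\dot\sigma_j}\,|\,X]=O_{ij}/N$. Theorem~\ref{thm-off} thus has the following immediate consequence.

\begin{corollary}
Let $X$ satisfy Assumption~\ref{as-iid}, let $f,g$ be fixed $C^2$ functions with disjoint compact supports in the open unit disk, and set $J(f):=\sum_if(\sigma_i)\dot\sigma_i$. Then, in $L^1$ as $N\to\infty$,
\[
\E\big[J(f)\overline{J(g)}\,\big|\,X\big]\longrightarrow-\frac1{\pi^2}\iint f(z)\overline{g(w)}\frac{1-z\overline w}{|z-w|^4}\dx^2z\,\dx^2w.
\]
\end{corollary}

\section{The Chalker--Mehlig Formula for Resolvents}\label{sect-res}

\subsection{A Priori Bounds}

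Fix $\zeta\in(0,1/100)$ and set $\eta_0:=N^{-1+\zeta}$. Define
\[
K_z^{(1)}:=(Y_zY_z^*+\eta_0^2)^{-1/2},\qquad K_z^{(2)}:=(Y_z^*Y_z+\eta_0^2)^{-1/2},\qquad \w^{st}_{zw}:=\la K_z^{(s)}K_w^{(t)}\ra^{1/2}.
\]
The \emph{weights} $\w^{st}_{zw}$ measure the overlap between the low-lying singular vectors of $Y_z$ and $Y_w$. Since $\zeta$ is arbitrary, we may drop factors $N^{C\zeta}$ from any $\prec$-bound for a quantity that does not depend on $\zeta$. From now on, $\delta$ is a parameter with $N^{-1/10}\leq\delta\leq1$.

\begin{lemma}\label{lem-apriori}
Under Assumption~\ref{as-iid}(i), uniformly in $z,w\in\D$ and $\delta$,
\[
\w^{12}_{zw}+\w^{21}_{zw}\prec1,\qquad \w^{11}_{zw}+\w^{22}_{zw}\prec\min\{|z-w|^{-1},\sqrt N\},\qquad \xi_z(\delta/N)\prec\frac{1}{\delta^2\sqrt N}.
\]
\end{lemma}

\subsection{Statement of the Resolvent Formula}

For $z\neq w$ and $\eta\geq0$, set
\[
h_\eta(z,w):=\la S_z(\eta)S_w(\eta)^*\ra,\qquad m(z,w):=\frac{1-z\overline w}{|z-w|^2}-1.
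\]
We do not claim that $h_\eta(z,w)$ concentrates when $\eta\leq1/N$. The next theorem identifies its mean and shows that its fluctuations at distant points are uncorrelated.

\begin{theorem}\label{thm-res}
Let $X$ satisfy Assumption~\ref{as-iid}(i), and set $\Delta(z,w):=|z-w|^2\big(h_{\delta/N}(z,w)-m(z,w)\big)$. Uniformly in $\delta$ and in distinct $z,w,z',w'\in\D$,
\[
\E\Delta(z,w)\prec\frac{\delta^{-9}}{\sqrt N|z-w|},\qquad
\E\Delta(z,w)\overline{\Delta(z',w')}\prec\frac{\delta^{-9}}{\sqrt N\min\{|z-w|,|z-z'|,|z-w'|\}}.
\]
\end{theorem}

The density assumption allows us to pass to $\eta=0$. Let $\lambda_z$ be the smallest singular value of $Y_z$, and set $b_z:=1+(N\lambda_z)^{-1}$.

\begin{lemma}\label{lem-remove}
Let $X$ satisfy Assumption~\ref{as-iid}, and fix $\gamma>0$ and $p\in(1,2)$. Uniformly in $\delta$ and in $z,w\in\D$ with $|z-w|\geq N^{-1/2+\gamma}$,
\[
\E(b_zb_w)^p\prec1,\qquad \E\big|h_0(z,w)-h_{\delta/N}(z,w)\big|\prec\frac{\delta^{1/2}}{|z-w|^2}.
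\]
\end{lemma}

Choosing $\delta=(N|z-w|^2)^{-1/20}$ in the last two statements gives a formula for the unregularized resolvent inside the spectrum.

\begin{corollary}
Under the assumptions of Lemma~\ref{lem-remove},
\[
\E\big\la(X-z)^{-1}(X^*-\overline w)^{-1}\big\ra=\frac{1-z\overline w+\cO\big((N|z-w|^2)^{-1/50}\big)}{|z-w|^2}-1.
\]
\end{corollary}

\section{Proofs}\label{sect-proofs}

\subsection{Resolvent Chains and Cumulant Expansion}

We call $Q,S^*,S,P$ \emph{blocks} of type $(1,1),(1,2),(2,1),(2,2)$, according to their position in~\eqref{eq-G}. A block of type $(s,t)$ \emph{starts} with $s$ and \emph{ends} with $t$. All blocks in this subsection have $z\in\D$ and $N^{-11/10}\leq\eta\leq1$. They satisfy
\begin{equation}\label{eq-alg}
SY=1-\eta P,\qquad YS=1-\eta Q,\qquad YP=\eta S^*,\qquad Y^*Q=\eta S.
\end{equation}
Let $\partial_{ab}$ and $\db_{ab}$ be the Wirtinger derivatives with respect to $X_{ab}$ and $\overline{X_{ab}}$. Then
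\begin{equation}\label{eq-der}
\db_{ab}P=-PE_{ba}S^*,\quad \db_{ab}Q=-S^*E_{ba}Q,\quad \db_{ab}S=PE_{ba}Q,\quad \db_{ab}S^*=-S^*E_{ba}S^*,
\end{equation}
and the formulas for $\partial_{ab}$ follow by taking adjoints. A derivative thus cuts a block into two and keeps the outer types. For $\db_{ab}$, the first piece ends with $2$ and the second starts with $1$.

\medskip
Set $V_z^{(s)}:=(K_z^{(s)})^{1/2}$. By the singular value decomposition, a block of type $(s,t)$ at $(z,\eta)$ can be written as
\begin{equation}\label{eq-factor}
V_z^{(s)}UV_z^{(t)},\qquad \|U\|\leq\max\{1,\eta_0/\eta\}.
\end{equation}
Comparing scalar functions of the singular values gives
\begin{equation}\label{eq-dyadic}
K_z^{(2)}\leq5\Big(1+\sum_{j\geq0:\,2^j\eta_0\leq1}P_z(2^j\eta_0)\Big),
\end{equation}
and likewise for $K_z^{(1)}$ and $Q_z$. Theorem~\ref{thm-LL} and $\|K_z^{(s)}\|\leq\eta_0^{-1}$ then yield
\begin{equation}\label{eq-basic}
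\max_a\|V_z^{(s)}e_a\|\prec1,\qquad \w^{st}_{zw}\prec\eta_0^{-1/2}\leq\sqrt N.
\end{equation}
In particular, the trace norm of a block with $\eta\geq\eta_0$ is $\cO_\prec(N)$.

\medskip
A \emph{chain} is a product of blocks. Where a block at $z$ ending with $s$ is followed by a block at $w$ starting with $t$, we speak of a \emph{junction} of weight $\w^{st}_{zw}$. It is \emph{mixed} if $s\neq t$. Let $\w(M)$ be the product of the weights of the junctions of a chain $M$. Let $\w_\circ(M)$ include also the junction from the last block to the first. We write $\nabla^k$ for any product of $k$ derivatives $\partial_{xy}$ or $\db_{xy}$.

\begin{lemma}\label{lem-chain}
Let $M,T$ be chains of lengths $n,n'$ in which every $\eta$ is at least $\eta_0/\omega$, where $\omega\geq1$. Then
\begin{align}
\nabla^kM_{ab}&\prec\omega^{n+k}N^{(n-1)/2}\w(M),\label{eq-open}\\
\nabla^k\la T\ra&\prec\omega^{n'+k}N^{n'/2-1}\w_\circ(T)\qquad\text{if }n'+k\geq2.\label{eq-closed}
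\end{align}
If $M$ starts with $s$ at $z$ and ends with $t$ at $w$, then
\begin{equation}\label{eq-cross}
\frac1{N^2}\sum_{a,b}M_{ba}\db_{ab}\la T\ra\prec\omega^{n+n'+1}N^{(n+n'-5)/2}\,\w(M)\,\w_\circ(T)\max_y\w^{t1}_{wy}\w^{2s}_{yz},
\end{equation}
where $y$ runs over the points at which the blocks of $T$ are taken.
\end{lemma}

\begin{proof}
Insert~\eqref{eq-factor}. Each junction produces a factor $V_z^{(s)}V_w^{(t)}$, whose Hilbert--Schmidt norm is $\sqrt N\w^{st}_{zw}$. Together with~\eqref{eq-basic}, this gives the case $k=0$. By~\eqref{eq-der}, a derivative of order $k\geq1$ is a sum of products of entries of chains. Each product has $k$ more blocks than the original, and contains each original junction once and no others. This proves~\eqref{eq-open} and~\eqref{eq-closed}. Finally, $\db_{ab}\la T\ra$ is a sum of terms $\pm N^{-1}T'_{ab}$, where $T'$ has length $n'+1$, starts with $1$, ends with $2$, and has $\w(T')=\w_\circ(T)$. The left side of~\eqref{eq-cross} is the sum of the terms $\pm N^{-2}\la MT'\ra$, and~\eqref{eq-closed} applies.
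\end{proof}

Call $F$ \emph{admissible} if it is a polynomial of bounded degree in the entries of boundedly many blocks, and the moduli of its coefficients sum to at most $N^C$. Such an $F$ is bounded by a power of $N$, so $\prec$-bounds may be used inside expectations. For every $D$ there is $k_0$ such that
\begin{equation}\label{eq-cum}
\E X_{ab}F=\frac1N\E\db_{ab}F+\sum_{k=2}^{k_0}N^{-(k+1)/2}\sum_{i+j=k}c_{ij}\E\partial_{ab}^i\db_{ab}^jF+\cO(N^{-D}),
\end{equation}
where the constants $c_{ij}$ are multiples of the cumulants of $\chi$. The remainder is estimated in Appendix~\ref{app-rem}. Complex conjugation gives the analogous formula for $\E\overline{X_{ab}}F$. Following~\cite{CES-functCLT,Reker}, we define the renormalized trace
\[
\un{XM}:=\la XM\ra-\frac1{N^2}\sum_{a,b}\db_{ab}M_{ba}.
\]
For admissible $\Phi$, it follows from~\eqref{eq-cum} that
\begin{equation}\label{eq-expand}
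\E\un{XM}\Phi=\frac1{N^2}\E\sum_{a,b}M_{ba}\db_{ab}\Phi+\sum_{k=2}^{k_0}\cE_k+\cO(N^{-D}),
\end{equation}
where
\begin{equation}\label{eq-Ek}
\cE_k=N^{-(k+3)/2}\sum_{a,b}\sum_{i+j=k}c_{ij}\E\partial_{ab}^i\db_{ab}^j(M_{ba}\Phi),\qquad |\cE_k|\leq CN^{-(k-1)/2}\max\E|\nabla^k(M_{ba}\Phi)|.
\end{equation}

We need five renormalized traces. Take the blocks at $z$ with parameter $\eta_1$ and those at $w$ with parameter $\eta_2$, and write $h=\la S_zS_w^*\ra$. Substituting $X=Y_z+z$ and using~\eqref{eq-alg} and~\eqref{eq-der}, we find
\begin{align}
\un{XP_z}&=\rho_z\overline{\xi_z}+\eta_1\la S_z^*\ra,\label{eq-a}\\
\un{XS_z}&=1-|z|^2+z\xi_z-(\rho_z+\eta_1)\rho_z,\label{eq-b}\\
\un{XS_zP_w}&=(z-w+\overline{\xi_w})\la S_zP_w\ra+\rho_w-(\rho_z+\eta_1)\la Q_zP_w\ra,\label{eq-c}\\
\un{XP_zP_w}&=(z-w+\overline{\xi_w})\la P_zP_w\ra+(\rho_z+\eta_1)\la S_z^*P_w\ra,\label{eq-d}\\
\un{XS_zS_w^*}&=(z-w+\overline{\xi_w})h+\overline{\xi_w}-w-(\rho_z+\eta_1)\la Q_zS_w^*\ra.\label{eq-e}
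\end{align}
Applying~\eqref{eq-alg} to $\la S_z(Y_w-Y_z)P_w\ra$ and $\la S_w^*(Y_w^*-Y_z^*)Q_z\ra$ also gives
\begin{align}
(z-w)\la S_zP_w\ra&=-\rho_w+\eta_1\la P_zP_w\ra+\eta_2h,\label{eq-J1}\\
(\overline z-\overline w)\la Q_zS_w^*\ra&=\rho_z-\eta_2\la Q_zQ_w\ra-\eta_1h.\label{eq-J2}
\end{align}

\subsection{Proof of Lemma~\ref{lem-apriori} (A Priori Bounds)}

We use the following consequence of Young's and Markov's inequalities. If $Z\geq0$, $\Theta>0$ is deterministic, and
\begin{equation}\label{eq-crit}
\E Z^p\prec\sum_{j=1}^p\Theta^j\,\E Z^{p-j}\qquad\text{for every fixed even }p,
\end{equation}
then $Z\prec\Theta$. In Steps~1--3 we take $\eta_1,\eta_2\in[\eta_0,1]$, so that $\omega=1$. By Theorem~\ref{thm-LL}, $c\leq\rho_z\leq C$ with overwhelming probability. Since $\eta_1\|P_z\|\leq1$ and $\eta_2\|S_w\|\leq1$, the trace norm bound and~\eqref{eq-J1} give
\begin{equation}\label{eq-J1b}
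(z-w)\la S_zP_w\ra\prec1.
\end{equation}
Suppose that all mixed weights on $\D^2$ are $\cO_\prec(\Psi)$ for a deterministic $\Psi\in[1,\sqrt N]$. By~\eqref{eq-basic}, this holds with $\Psi=\sqrt N$.

\medskip
\underline{Step 1 (bound on $\xi$):} We claim that
\begin{equation}\label{eq-xi}
\xi_z(\eta_1)\prec\Theta:=\eta_1+\Psi N^{-1/2}.
\end{equation}
Multiply~\eqref{eq-a} by $\Phi=\xi_z|\xi_z|^{p-2}$. Since $\rho_z\geq c$ and $\la S_z^*\ra\prec1$,
\[
\E|\xi_z|^p\prec|\E\un{XP_z}\Phi|+\eta_1\E|\xi_z|^{p-1}+N^{-D}.
\]
The junction in $\la S_z\ra$ and in $\la S_z^*\ra$ is mixed, so $\nabla^k\xi_z\prec\Psi N^{-1/2}$ for $k\geq1$. By~\eqref{eq-cross}, the first term in~\eqref{eq-expand} is $\cO_\prec(N^{-3/2}\Psi^2\sqrt N)\,\E|\xi_z|^{p-2}$. A term of $\cE_k$ in which $j$ factors of $\Phi$ are differentiated is $\cO_\prec(N^{-1/2}(\Psi N^{-1/2})^j)\,\E|\xi_z|^{p-1-j}$. Thus~\eqref{eq-crit} holds, and~\eqref{eq-xi} follows.

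\medskip
\underline{Step 2 (mixed weights):} Let $\mu:=\la Q_zP_w\ra\geq0$. The trace norm bound and~\eqref{eq-closed} give $\la S_zP_w\ra\prec\min\{\eta_2^{-1},\Psi\eta_0^{-1/2}\}$. Combining this with~\eqref{eq-xi} and~\eqref{eq-J1b}, we obtain from~\eqref{eq-c}
\[
(\rho_z+\eta_1)\mu=-\un{XS_zP_w}+\cO_\prec(1+\Psi^2N^{-\zeta/2}).
\]
Multiply by $\Phi=\mu^{p-1}$ and apply~\eqref{eq-expand}. Four of the five junctions in~\eqref{eq-cross} are mixed, so the first term is $\cO_\prec(\Psi^4N^{-\zeta/2})\,\E\mu^{p-2}$. Moreover, $\nabla^k\mu\prec\Psi^2$ and $\nabla^k(S_zP_w)_{ba}\prec\sqrt N\Psi$. A term of $\cE_k$ in which $j$ factors of $\Phi$ are differentiated is therefore bounded by $\E\mu^{p-1-j}$ times
\begin{equation}\label{eq-power}
N^{-(k-2)/2}\Psi^{2j+1}\leq\Psi^{2j+3-k}\leq(\Psi^{5/3})^{j+1},
\end{equation}
where we used $\Psi\leq\sqrt N$, $j\leq k$ and $k\geq2$. By~\eqref{eq-crit},
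\[
\mu\prec\Psi^2N^{-\zeta/4}+\Psi^{5/3}\leq2\Psi^{2-\zeta/2}.
\]
Summing over the dyadic scales in~\eqref{eq-dyadic}, we see that all mixed weights are $\cO_\prec(\Psi^{1-\zeta/4})$. For any $\varepsilon>0$, finitely many iterations reach $\Psi\leq N^\varepsilon$. Hence the mixed weights are $\cO_\prec(1)$, and~\eqref{eq-xi} holds with $\Psi=1$.

\medskip
\underline{Step 3 (the other weights):} Let $d:=|z-w|$. By~\eqref{eq-basic}, we may assume $d\geq N^{-1/2}$. Suppose that $\w^{22}_{zw}\prec L:=\Lambda/d$ with $1\leq\Lambda\leq\sqrt Nd$. This holds for $\Lambda=\sqrt Nd$. Let $q:=\la P_zP_w\ra\geq0$. Then $q\prec\min\{\eta_2^{-1},L^2\}$, so $\xi_wq\prec1+L$. Since $\la S_z^*P_w\ra=\overline{\la S_zP_w\ra}$, it follows from~\eqref{eq-d} and~\eqref{eq-J1b} that
\[
q=\frac{\un{XP_zP_w}}{z-w}+\cO_\prec(\Lambda d^{-2}).
\]
Multiply by $\Phi=q^{p-1}$ and apply~\eqref{eq-expand}. In~\eqref{eq-cross}, three weights are $\cO_\prec(L)$, one is mixed, and the last is $\cO_\prec(\sqrt N)$. After division by $d$, the first term is thus $\cO_\prec(\Lambda^3d^{-4})\,\E q^{p-2}$. Next, $\nabla^kq\prec L^2$ and $\nabla^k(P_zP_w)_{ba}\prec\sqrt NL$. As in~\eqref{eq-power}, the terms of $\cE_k/d$ are bounded by $\E q^{p-1-j}$ times
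\[
N^{-(k-2)/2}L^{2j+1}d^{-1}\leq C(\Lambda^{5/3}d^{-2})^{j+1}.
\]
Hence $q\prec\Lambda^{5/3}d^{-2}$, and~\eqref{eq-dyadic} allows us to replace $\Lambda$ by $\Lambda^{5/6}$. Iteration gives $\w^{22}_{zw}\prec1/d$. The same argument applied to $X^*$ gives the bound for $\w^{11}_{zw}$.

\medskip
\underline{Step 4 ($\xi$ below the level spacing):} Let $\eta=\delta/N$ and $\omega=N^\zeta/\delta$. We have
\[
S_z(\eta)-S_z(\eta_0)=\frac{\eta_0^2-\eta^2}{\eta_0}P_z(\eta_0)S_z(\eta).
\]
One of the two junctions in $\la P_z(\eta_0)S_z(\eta)\ra$ is mixed. By~\eqref{eq-closed} and~\eqref{eq-basic}, $\xi_z(\eta)-\xi_z(\eta_0)\prec\omega^2\sqrt{\eta_0}$. Since $\xi_z(\eta_0)\prec N^{-1/2}$ and $\zeta$ is arbitrary, the last claim follows.\qed

\subsection{Proof of Theorem~\ref{thm-res} (Formula for Resolvents)}

We first prove the estimate that replaces isotropic resummation. Fix $a$, and let $D_\theta$ be the diagonal matrix with $\re^{\ri\theta}$ in position $a$ and $1$ elsewhere. We say that $F$ has \emph{charge} $\nu\in\mathbb Z$ if $F(D_\theta XD_\theta^*)=\re^{\ri\nu\theta}F(X)$ for all $\theta$.

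\begin{lemma}\label{lem-charge}
If $F$ is admissible and has nonzero charge, then for every $D$ there is $k_0$ such that
\[
|\E F|\leq C\sum_{k=3}^{k_0}N^{1-k/2}\max\E|\nabla^kF|+N^{-D}.
\]
\end{lemma}

\begin{proof}
Differentiating at $\theta=0$ gives
\[
\nu F=\sum_{c\neq a}\big(X_{ac}\partial_{ac}-\overline{X_{ac}}\db_{ac}-X_{ca}\partial_{ca}+\overline{X_{ca}}\db_{ca}\big)F.
\]
Apply~\eqref{eq-cum} to each term. The leading contributions of $X_{ac}\partial_{ac}F$ and $\overline{X_{ac}}\db_{ac}F$ both equal $N^{-1}\E\partial_{ac}\db_{ac}F$ and cancel. The same holds for the entry $(c,a)$. What remains is bounded as claimed.
\end{proof}

Take $\eta_1=\eta_2=\eta=\delta/N$, and set $\omega=N^\zeta/\delta\leq N^{1/8}$, $d=|z-w|$ and
\[
M:=(\overline z-\overline w)S_zS_w^*-S_z.
\]
Multiply~\eqref{eq-e} by $\overline z-\overline w$, insert~\eqref{eq-J2} and subtract~\eqref{eq-b}. The term $(\rho_z+\eta)\rho_z$, for which no law of large numbers is available at this $\eta$, cancels. Since $d^2m(z,w)=1-|z|^2-|w|^2+\overline zw$, we obtain the exact identity
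\begin{equation}\label{eq-master}
\Delta(z,w)=\un{XM}-(\overline z-\overline w)\overline{\xi_w}(h+1)-\eta(\rho_z+\eta)\big(\la Q_zQ_w\ra+h\big)+z\xi_z.
\end{equation}
By Lemmas~\ref{lem-apriori} and~\ref{lem-chain}, both $h$ and $\la Q_zQ_w\ra$ are $\cO_\prec(\omega^2\min\{d^{-2},N\})$. Also $\rho_z\prec\omega$ and $\xi_z,\xi_w\prec\omega^2N^{-1/2}$. Therefore
\begin{equation}\label{eq-master2}
\Delta(z,w)=\un{XM}+\cO_\prec\Big(\frac{\omega^4}{\sqrt Nd}\Big).
\end{equation}
Let $\Phi=1$ or $\Phi=\overline{\Delta(z',w')}$. In the second case, $\Phi$ equals $|z'-w'|^2\la S_{w'}S_{z'}^*\ra$ plus a bounded constant. The same two lemmas give, for every $k\geq0$,
\begin{equation}\label{eq-derPhi}
\nabla^k\Phi\prec\omega^{2+k},\qquad \nabla^k(M_{ba}\Phi)\prec\sqrt N\omega^{4+k}.
\end{equation}
We now estimate the terms of~\eqref{eq-expand}.

\medskip
\underline{The first term:} It vanishes for $\Phi=1$. Otherwise, let $r:=\min\{|z-z'|,|z-w'|\}$ and apply~\eqref{eq-cross} with $T=S_{w'}S_{z'}^*$, for which $|z'-w'|^2\w_\circ(T)\prec1$. The chain $S_zS_w^*$ starts and ends with $2$ and has $d\,\w(S_zS_w^*)\prec1$. One of the two new junctions is mixed, and the other has weight $\cO_\prec(1/r)$. The contribution is $\cO_\prec(\omega^5N^{-1/2}r^{-1})$. For the chain $S_z$, the product of the two new weights is $\cO_\prec(\sqrt N/r)$, and the contribution is $\cO_\prec(\omega^4N^{-1/2}r^{-1})$.

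\medskip
\underline{The terms $k\geq3$:} By~\eqref{eq-Ek} and~\eqref{eq-derPhi}, $\cE_k\prec N^{-(k-2)/2}\omega^{4+k}\leq\omega^7N^{-1/2}$.

\medskip
\underline{The term $k=2$:} The summands with $a=b$ contribute $\cO_\prec(\omega^6/N)$. Let $a\neq b$. Conjugating $X$ by $D_\theta$ conjugates every block by $D_\theta$, so $M_{ba}\Phi$ has charge $-1$. Each of $\partial_{ab}$ and $\db_{ab}$ changes the charge by $\pm1$. For $i+j=2$, the function $\partial_{ab}^i\db_{ab}^j(M_{ba}\Phi)$ thus has odd charge. By Lemma~\ref{lem-charge} and~\eqref{eq-derPhi}, its expectation is $\cO_\prec(\omega^9)$. Hence $\cE_2\prec\omega^9N^{-1/2}$.

\medskip
Multiplying~\eqref{eq-master2} by $\Phi$, inserting these three bounds and recalling that $\zeta$ is arbitrary proves the theorem.\qed

\subsection{Proof of Lemma~\ref{lem-remove} (Removing the Regularization)}

Call a random variable $Z\geq1$ \emph{harmless} if $Z\prec1$ and, for every fixed $k$, $\E Z^k$ is bounded by a power of $N$. Then $\E Z^k\prec1$ for every $k$. By H\"older's inequality, for $F\geq0$ and harmless $Z$,
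\begin{equation}\label{eq-Holder}
\E[F^p/Z]\prec1\ \text{ for all }p\in(1,2)\quad\Longrightarrow\quad\E F^p\prec1\ \text{ for all }p\in(1,2).
\end{equation}

\underline{Step 1 (two columns):} Fix a set $I$ of two indices, with complement $J$. Let $\cN_z$ be an $N\times2$ matrix with orthonormal columns that are orthogonal to the columns of $Y_z$ indexed by $J$. We choose it as a function of those columns. Let $A_z$ be the $2\times2$ matrix formed by the columns $I$ of $\sqrt N\cN_z^*Y_z$, whose other columns vanish. The rows $I$ of $Y_z^{-1}$ then equal $\sqrt NA_z^{-1}\cN_z^*$, so
\begin{equation}\label{eq-rows}
\|e_a^*Y_z^{-1}\|\leq\sqrt N\|A_z^{-1}\|,\qquad a\in I.
\end{equation}
Let $\theta\leq1$ be the smallest singular value of the $N\times4$ matrix $(\cN_z,\cN_w)$. We claim that
\[
Z:=\theta^{-16}(1+\|A_z\|)^9(1+\|A_w\|)^9
\]
is harmless.

\medskip
Let $u$ be a unit vector such that $\alpha:=Y_z^*u$ is supported on $I$. By Theorem~\ref{thm-LL}, with overwhelming probability and simultaneously for all such $u$,
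\[
1=\alpha^*(Y_z^*Y_z)^{-1}\alpha\geq\eta_0^{-1}\alpha^*P_z(\eta_0)\alpha\geq c\,\eta_0^{-1}\|\alpha\|^2.
\]
Thus $\|A_z\|\prec1$, and likewise $\|A_w\|\prec1$. Moreover, $u=\eta_0Q_z(\eta_0)u+S_z(\eta_0)^*\alpha$ by~\eqref{eq-alg}. Using~\eqref{eq-factor} and~\eqref{eq-basic}, we get
\begin{equation}\label{eq-u}
u=V_z^{(1)}x\qquad\text{with}\quad\|x\|\prec\sqrt{\eta_0}.
\end{equation}
Consequently, $\|\cN_z^*\cN_w\|\prec\eta_0\sqrt N\w^{11}_{zw}\prec N^{\zeta-\gamma}$. Taking $\zeta<\gamma$, we conclude that $\theta^2=1-\|\cN_z^*\cN_w\|\geq1/2$ with overwhelming probability. This shows that $Z\prec1$.

\medskip
For the moments of $Z$, put $\kappa:=\|X\|+1$, so that $\|A_z\|,\|A_w\|\leq\sqrt N\kappa$. Choose $u,u'$ in the ranges of $\cN_z,\cN_w$ with $\|u\|^2+\|u'\|^2=1$ and $\|u+u'\|=\theta$. By symmetry, we may assume $\|u\|^2\geq1/2$. Since $(Y_z^*u)_J=(Y_w^*u')_J=0$, we have $(Y_w^*(u+u'))_J=(\overline z-\overline w)u_J$. Hence $|z-w|\,\|u_J\|\leq\kappa\theta$. Let $s_I$ be the smallest singular value of the $(N-2)\times2$ matrix $(X_{IJ})^*$. The equation $(Y_z^*u)_J=0$ also gives $s_I\|u_I\|\leq\kappa\|u_J\|$. Therefore
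\[
\theta^{-1}\leq\sqrt2\,\kappa\,(1+\kappa/s_I)\,|z-w|^{-1}.
\]
The smallest singular value of a $2\times2$ matrix is at least $2^{-1/2}$ times the smaller of the distances from one column to the span of the other. By Theorem~\ref{thm-RV}, for a $2\times2$ submatrix of $(X_{IJ})^*$ it is at most $t$ with probability at most $CNt^2$. Using $k$ disjoint submatrices gives $\P(s_I\leq t)\leq(CNt^2)^k$ for every fixed $k$. All moments of $s_I^{-1}$ and $\kappa$ are thus bounded by powers of $N$, and $Z$ is harmless.

\medskip
Now condition on the columns $J$. The pair $(A_z,A_w)\in\R^{16}$ is an affine image of the columns $I$ of $\sqrt NX$, and the $16$ singular values of the linear part are at least $\theta$. By Theorem~\ref{thm-RV}, its conditional density is at most $C\theta^{-16}$. For $p<2$, the function $\|A^{-1}\|^p$ is locally integrable on $\C^{2\times2}$, as one sees by integrating over one column at a time. By scaling,
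\[
\int_{\C^{2\times2}}(1+\|A^{-1}\|)^p(1+\|A\|)^{-9}\,\dx A<\infty.
\]
It follows that $\E[(1+\|A_z^{-1}\|)^p(1+\|A_w^{-1}\|)^p/Z]\leq C$. Any two indices $a,b$ lie in some $I$, so~\eqref{eq-Holder} and~\eqref{eq-rows} give, for all $p\in(1,2)$,
\begin{equation}\label{eq-tworows}
\max_{a,b}\E\big(1+N^{-1/2}\|e_a^*Y_z^{-1}\|\big)^p\big(1+N^{-1/2}\|e_b^*Y_w^{-1}\|\big)^p\prec1.
\end{equation}

\underline{Step 2 (smallest singular values):} Let $v$ be a unit right singular vector of $Y_z$ for $\lambda_z$. If $\lambda_z\leq1/N$, then $|v_a|^2\leq\sqrt2\eta_0(K_z^{(2)})_{aa}$. Hence $Z_z:=1+N\|v\|_\infty^2\mathbf 1(\lambda_z\leq1/N)$ is harmless. Since $|v_a|\leq\lambda_z\|e_a^*Y_z^{-1}\|$, we have
\[
1=\sum_a|v_a|^2\leq\|v\|_\infty^{2-p}\lambda_z^p\sum_a\|e_a^*Y_z^{-1}\|^p,
\]
and therefore
\[
b_z^p\leq CZ_z\frac1N\sum_a\big(1+N^{-1/2}\|e_a^*Y_z^{-1}\|\big)^p.
\]
Multiply this by the same bound for $w$. Then~\eqref{eq-tworows} and~\eqref{eq-Holder} yield $\E(b_zb_w)^p\prec1$.

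\medskip
\underline{Step 3 (comparison of $h_0$ and $h_\eta$):} Let $\eta=\delta/N$ and write $S_z(t)=V_z^{(2)}U_tV_z^{(1)}$ for $t\in\{0,\eta\}$. The singular value decomposition gives
\[
\|U_t\|\leq1+\frac{\eta_0}{\lambda_z}\leq N^\zeta b_z,\qquad \|U_0-U_\eta\|\leq N^\zeta b_z\frac{\eta^2}{\lambda_z^2+\eta^2}\leq N^\zeta\delta^{1/2}b_z^{3/2}.
\]
Hence $|h_0-h_\eta|\leq2N^{2\zeta}\delta^{1/2}(b_zb_w)^{3/2}\,\w^{11}_{zw}\w^{22}_{zw}$. The second claim follows from H\"older's inequality, Step~2 with $p=7/4$, and Lemma~\ref{lem-apriori}.\qed

\subsection{Proof of Theorem~\ref{thm-off} (Off-Diagonal Overlaps)}

Set $\psi:=\partial_{\overline z}\partial_w\phi$. We have
\[
h_0(z,w)=\frac1N\sum_{i,j}\frac{O_{ij}}{(\sigma_i-z)(\overline{\sigma_j}-\overline w)},\qquad \partial_{\overline z}\partial_wm(z,w)=-\frac{1-z\overline w}{|z-w|^4}.
\]
Apply the Cauchy--Pompeiu formula in both variables to the sum in~\eqref{eq-off}, and integrate by parts in the integral. Since $\phi$ vanishes near the diagonal, the expression inside the modulus equals
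\[
\frac1{\pi^2}\iint\psi\,(h_0-m)\,\dx^2z\,\dx^2w.
\]
On the support of $\psi$, we have $|\psi|/|z-w|^2\leq C\ell^{-4}$, and this support has volume at most $C\ell^4$. Lemma~\ref{lem-remove}, with $\gamma/2$ in place of $\gamma$, gives
\[
\E\Big|\iint\psi\,(h_0-h_{\delta/N})\Big|\prec\delta^{1/2}.
\]
The average of $|z-z'|^{-1}$ over $z'$ in a disk of radius $\ell$ is at most $C/\ell$. Expanding the square and applying Theorem~\ref{thm-res}, we thus get
\[
\E\Big|\iint\psi\,(h_{\delta/N}-m)\Big|^2\prec\frac{\delta^{-9}}{\sqrt N\ell}.
\]
With $\delta=(N\ell^2)^{-1/20}$, the left side of~\eqref{eq-off} is $\cO_\prec((N\ell^2)^{-1/40})$. Since $N\ell^2\geq N^{2\gamma}$, this proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm-diag} (Diagonal Overlaps)}

The link between $O_{ii}$ and $\rho_z^2$ at small $\eta$ goes back to~\cite{JNNPZ}. We make it quantitative by comparing both quantities with one expression. Write $Y_z=(y,Y')$, where $y$ is the first column. Let $u$ be a unit vector orthogonal to the range of $Y'$, chosen as a function of $Y'$, and set $t_0:=\sqrt Nz\overline{u_1}$. For given $u$, let $\mathsf p_u$ be the density of $\sum_c\overline{u_c}\chi_c$, where the $\chi_c$ are independent copies of $\chi$. For fixed $z$, all $u_c$ are almost surely nonzero. Then $\mathsf p_u$ is a convolution of bounded densities and hence continuous.

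\medskip
\underline{Step 1 (an exact formula):} We claim that
\begin{equation}\label{eq-exact}
\cO_1(z)=N\,\E\,\mathsf p_u(t_0).
\end{equation}
Fix $c$ and condition on all entries except $X_{c1}$. Then $\det Y_z=C_c(z)(X_{c1}-\varphi_c(z))$, where the cofactor $C_c$ is almost surely a nonzero polynomial of degree at most $N-1$. The function $\varphi_c$ is rational and non-constant, because $\det Y_z$ has degree $N$. First-order perturbation theory gives $\partial\sigma_i/\partial X_{c1}=(\Pi_i)_{1c}$. This vanishes if $C_c(\sigma_i)=0$. The other eigenvalues are the solutions of $\varphi_c(z)=X_{c1}$, apart from a null set of values of $X_{c1}$, and they satisfy $(\Pi_i)_{1c}=1/\varphi_c'(\sigma_i)$. Let $\mathsf p$ be the density of $X_{c1}$. For measurable $f\geq0$, the change of variables $X_{c1}=\varphi_c(z)$ yields
\[
\E\sum_if(\sigma_i)|(\Pi_i)_{1c}|^2=\int f(z)\,\E\,\mathsf p(\varphi_c(z))\,\dx^2z.
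\]
For fixed $z$, the cofactors are proportional to $\overline{u_c}$, so $X_{c1}-\varphi_c(z)=u^*y/\overline{u_c}$. Averaging $\mathsf p(\varphi_c(z))$ over the first column gives the density of this variable at zero, which is $N|u_c|^2\mathsf p_u(t_0)$. Now sum over $c$. We have $O_{ii}=\sum_{a,c}|(\Pi_i)_{ac}|^2$, and the law of $X$ is invariant under simultaneous permutations of rows and columns. This proves~\eqref{eq-exact}.

\medskip
Since $Y_z^*u$ is supported on $\{1\}$, \eqref{eq-u} and~\eqref{eq-basic} give $\|u\|_\infty\prec N^{-1/2}$. Moreover, $\mathsf p_u\leq C$ by Theorem~\ref{thm-RV}. The local limit theorem in Appendix~\ref{app-LLT} therefore shows that
\begin{equation}\label{eq-step1}
\frac\pi N\cO_1(z)=\E\re^{-|t_0|^2}+\cO_\prec(N^{-1/2}).
\end{equation}

\underline{Step 2 (the resolvent side):} Let $\eta=\delta/N$ and $\omega=N^\zeta/\delta$, and drop the subscript $z$ from $P$ and $\rho$. By~\eqref{eq-expand} with $\Phi=1$ and~\eqref{eq-open}, we have $\E\un{XS_z}\prec\omega^3N^{-1/2}$. Permutation invariance, \eqref{eq-b} and Lemma~\ref{lem-apriori} give
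\[
\E P_{11}\rho=\E\rho^2=1-|z|^2+\cO_\prec(\omega^3N^{-1/2}).
\]
Replace the entries of the first column of $X$, one at a time, by complex Gaussians with the same first and second moments. Theorem~\ref{thm-LL}, and hence~\eqref{eq-basic}, holds for all intermediate matrices. Their blocks have entries $\cO_\prec(\omega)$, and by Appendix~\ref{app-rem} this remains true if the entry being replaced is multiplied by a number in $[0,1]$. The third derivatives of $P_{11}\rho$ are thus $\cO_\prec(\omega^5)$. By Taylor's theorem, each replacement costs $\cO_\prec(\omega^5N^{-3/2})$. Writing $\widehat\E$ for the expectation with a Gaussian first column, we obtain
\begin{equation}\label{eq-step2}
\widehat\E P_{11}\rho=1-|z|^2+\cO_\prec(\delta^{-5}N^{-1/2}).
\end{equation}

\underline{Step 3 (integrating out the Gaussian column):} Let $\lambda_j'$ be the $N-1$ singular values of $Y'$, and let $y_j$ be the components of $y$ along the corresponding left singular vectors. Set $t:=\sqrt Nu^*y$ and
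\[
R:=\frac1N\Big(1+\sum_j\frac{|y_j|^2}{\lambda_j'^2+\eta^2}\Big),\qquad R':=\frac1N\Big(1+\sum_j\frac{\lambda_j'^2|y_j|^2}{(\lambda_j'^2+\eta^2)^2}\Big),\qquad \rho':=\frac1N\sum_j\frac{\eta}{\lambda_j'^2+\eta^2}.
\]
Block inversion of $Y_z^*Y_z+\eta^2$ gives, for every $\eta>0$,
\begin{equation}\label{eq-Schur}
P_{11}=\frac{N\eta}{|t|^2+(N\eta)^2R},\qquad \rho=\rho'+P_{11}R'.
\end{equation}
Given $Y'$, the variable $t$ has density $\pi^{-1}\re^{-|t+t_0|^2}$ and is independent of the $y_j$. With $\beta:=\delta\sqrt R$, the kernel $\beta^2(|t|^2+\beta^2)^{-2}$ has integral $\pi$ and first absolute moment $C\beta$. The density of $t$ is bounded and Lipschitz, and $R\geq1/N$. Hence the expectation over $t$ satisfies
\begin{equation}\label{eq-Et}
\E_tP_{11}^2R'=\frac{R'}R\Big(\re^{-|t_0|^2}+\cO(\min\{1,\beta\})\Big),\qquad \E_tP_{11}\leq C\delta\log N.
\end{equation}
We always have $0\leq R'\leq R$ and $\rho'\leq\rho\prec\omega$.

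\medskip
Let $\Omega:=\{N\min_j\lambda_j'\geq\delta^{1/2}\}$. The matrix $Y'$ was not changed in Step~2, and $\min_j\lambda_j'\geq\lambda_z$. Lemma~\ref{lem-remove}, with any $w\in\D$ at distance at least $1/2$ from $z$, gives $\P(\Omega^c)\leq\delta^{1/2}\E b_z\prec\delta^{1/2}$. On $\Omega$, we have $R'\geq(1-\delta)R$ and
\[
(\lambda_j'^2+\eta^2)^{-1}\leq2N^{2\zeta}\delta^{-1}(\lambda_j'^2+\eta_0^2)^{-1}.
\]
By Theorem~\ref{thm-LL} and~\eqref{eq-Schur} at $\eta_0$, both $R(\eta_0)$ and $\rho'(\eta_0)$ are bounded with overwhelming probability. Thus $\beta\prec\delta^{1/2}$ and $\rho'\prec1$ on $\Omega$. It now follows from~\eqref{eq-Schur} and~\eqref{eq-Et} that
\begin{equation}\label{eq-step3}
\widehat\E P_{11}\rho=\E\re^{-|t_0|^2}+\cO_\prec(\delta^{1/2}).
\end{equation}
Combining~\eqref{eq-step1}, \eqref{eq-step2} and~\eqref{eq-step3} with $\delta=N^{-1/11}$ gives $\frac\pi N\cO_1(z)=1-|z|^2+\cO_\prec(N^{-1/22})$.\qed

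\appendix
\section{The Remainder in the Cumulant Expansion}\label{app-rem}

If $F$ is a polynomial of degree at most $k_0$ in $X_{ab}$ and $\overline{X_{ab}}$, then~\eqref{eq-cum} holds without remainder by the moment-cumulant relation (see~\cite{KKP,HK}). Apply this, conditionally on the other entries, to the Taylor polynomial of $F$ at $X_{ab}=0$. By Taylor's theorem and the Cauchy--Schwarz inequality, the remainder is at most
\[
C_{k_0}N^{-(k_0+2)/2}\big(\E\sup|\nabla^{k_0+1}F|^2\big)^{1/2}.
\]
Here the supremum is over the derivatives in the entry $(a,b)$ and over the matrices obtained by multiplying $X_{ab}$ by a number in $[0,1]$.

By~\eqref{eq-factor} and~\eqref{eq-basic}, with overwhelming probability all entries of the resolvents $G$ in $F$ are at most $N^{1/6}$, and $|X_{ab}|\leq N^{-1/3}$. On this event, the resolvent identity shows that a modified resolvent $G'$ satisfies
\[
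\max|G'_{xy}|\leq\max|G_{xy}|+2N^{-1/6}\max|G'_{xy}|,
\]
so $\max|G'_{xy}|\leq2\max|G_{xy}|$. The supremum is then at most $C_{k_0}N^{C+k_0/6}$, with $C$ independent of $k_0$. On the complementary event, we use $\|G'\|\leq N^2$. The remainder is therefore $\cO(N^{C-k_0/3})$, which is $\cO(N^{-D})$ for large $k_0$.

\section{A Local Limit Theorem}\label{app-LLT}

Let $u$ be a unit vector with $\kappa:=\|u\|_\infty\leq1/2$. We show that
\[
\sup_{t\in\C}\big|\mathsf p_u(t)-\pi^{-1}\re^{-|t|^2}\big|\leq C\kappa.
\]
The characteristic function $\widehat\chi(s):=\E\re^{\ri\Re(\overline s\chi)}$ is square integrable, because $\chi$ has a bounded density. It satisfies $|\widehat\chi(s)|\leq\re^{-c\min\{1,|s|^2\}}$ and $\widehat\chi(s)=\re^{-|s|^2/4}+\cO(|s|^3)$. The characteristic function of $\mathsf p_u$ is $\prod_a\widehat\chi(u_as)$. For $|s|\leq1/\kappa$, a telescoping sum shows that it differs from $\re^{-|s|^2/4}$ by at most $C\kappa|s|^3\re^{-c|s|^2}$. For each $a$ with $u_a\neq0$, splitting the integral at $|u_as|=1$ gives
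\[
\int_{|s|>1/\kappa}|\widehat\chi(u_as)|^{1/|u_a|^2}\dx^2s\leq\int_{|s|>1/\kappa}\re^{-c|s|^2}\dx^2s+|u_a|^{-2}\re^{-c(|u_a|^{-2}-2)}\|\widehat\chi\|_{L^2}^2\leq C\kappa.
\]
By H\"older's inequality with exponents $|u_a|^{-2}$, the integral of $\prod_a|\widehat\chi(u_as)|$ over $|s|>1/\kappa$ is at most $C\kappa$. Fourier inversion completes the proof.

\begin{thebibliography}{99}

\bibitem{ATTZ} G.~Akemann, R.~Tribe, A.~Tsareas, and O.~Zaboronski. On the determinantal structure of conditional overlaps for the complex Ginibre ensemble. \emph{Random Matrices: Theory Appl.}, 9, 2020.

\bibitem{AEK} J.~Alt, L.~Erd\H{o}s, and T.~Kr\"uger. Local inhomogeneous circular law. \emph{Ann. Appl. Probab.}, 28:148--203, 2018.

\bibitem{BKMS} J.~Banks, A.~Kulkarni, S.~Mukherjee, and N.~Srivastava. Gaussian regularization of the pseudospectrum and Davies' conjecture. \emph{Comm. Pure Appl. Math.}, 74, 2021.

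\bibitem{BCH} P.~Bourgade, G.~Cipolloni, and J.~Huang. Fluctuations for non-Hermitian dynamics. \emph{Preprint}, 2024.

\bibitem{BD} P.~Bourgade and G.~Dubach. The distribution of overlaps between eigenvectors of Ginibre matrices. \emph{Probab. Theory Relat. Fields}, 177:397--464, 2020.

\bibitem{CM1} J.~T. Chalker and B.~Mehlig. Eigenvector statistics in non-Hermitian random matrix ensembles. \emph{Phys. Rev. Lett.}, 81:3367--3370, 1998.

\bibitem{CEHS} G.~Cipolloni, L.~Erd\H{o}s, J.~Henheik, and D.~Schr\"oder. Optimal lower bound on eigenvector overlaps for non-Hermitian random matrices. \emph{J. Funct. Anal.}, 287:110495, 2024.

\bibitem{CES-optimalLL} G.~Cipolloni, L.~Erd\H{o}s, and D.~Schr\"oder. Optimal multi-resolvent local laws for Wigner matrices. \emph{Electron. J. Probab.}, 27:1--38, 2022.

\bibitem{CES-functCLT} G.~Cipolloni, L.~Erd\H{o}s, and D.~Schr\"oder. Functional central limit theorems for Wigner matrices. \emph{Ann. Appl. Probab.}, 33:447--489, 2023.

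\bibitem{CEX} G.~Cipolloni, L.~Erd\H{o}s, and Y.~Xu. Optimal decay of eigenvector overlap for non-Hermitian random matrices. \emph{Preprint}, 2024.

\bibitem{CR} N.~Crawford and R.~Rosenthal. Eigenvector correlations in the complex Ginibre ensemble. \emph{Ann. Appl. Probab.}, 32, 2022.

\bibitem{EJ-CLT} L.~Erd\H{o}s and H.~C. Ji. Functional CLT for non-Hermitian random matrices. \emph{Preprint, arXiv:2112.11382}, 2021.

\bibitem{EJ-Wegner} L.~Erd\H{o}s and H.~C. Ji. Wegner estimate and upper bound on the eigenvalue condition number of non-Hermitian random matrices. \emph{Comm. Pure Appl. Math.}, 77:3785--3840, 2024.

\bibitem{EKR} L.~Erd\H{o}s, T.~Kr\"uger, and D.~Renfrew. Power law decay for systems of randomly coupled differential equations. \emph{SIAM J. Math. Anal.}, 50, 2018.

\bibitem{Fyodorov} Y.~V. Fyodorov. On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry. \emph{Commun. Math. Phys.}, 363:579--603, 2018.

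\bibitem{HK} Y.~He and A.~Knowles. Mesoscopic eigenvalue statistics of Wigner matrices. \emph{Ann. Appl. Probab.}, 27:1510--1550, 2017.

\bibitem{JNNPZ} R.~A. Janik, W.~N\"orenberg, M.~A. Nowak, G.~Papp, and I.~Zahed. Correlations of eigenvectors for non-Hermitian random-matrix models. \emph{Phys. Rev. E}, 60:2699--2705, 1999.

\bibitem{KKP} A.~M. Khorunzhy, B.~A. Khoruzhenko, and L.~A. Pastur. Asymptotic properties of large random matrices with independent entries. \emph{J. Math. Phys.}, 37:5033--5060, 1996.

\bibitem{CM2} B.~Mehlig and J.~T. Chalker. Statistical properties of eigenvectors in non-Hermitian Gaussian random matrix ensembles. \emph{J. Math. Phys.}, 41:3233--3256, 2000.

\bibitem{NT} M.~A. Nowak and W.~Tarnowski. Probing non-orthogonality of eigenvectors in non-Hermitian matrix models: diagrammatic approach. \emph{J. High Energy Phys.}, 2018(6):152, 2018.

\bibitem{Osman} M.~Osman. Universality for diagonal eigenvector overlaps of non-Hermitian random matrices. \emph{Preprint}, 2024.

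\bibitem{Reker} J.~Reker. Multi-point functional central limit theorem for Wigner matrices. \emph{Preprint}, 2023.

\bibitem{RV} M.~Rudelson and R.~Vershynin. Small ball probabilities for linear images of high-dimensional distributions. \emph{Int. Math. Res. Not.}, 2015(19):9594--9617, 2015.

\bibitem{SX} K.~Schnelli and Y.~Xu. Convergence rate to the Tracy--Widom laws for the largest eigenvalue of Wigner matrices. \emph{Commun. Math. Phys.}, 393:839--907, 2022.

\bibitem{WS} M.~Walters and S.~Starr. A note on mixed matrix moments for the complex Ginibre ensemble. \emph{J. Math. Phys.}, 56:013301, 2015.

\end{thebibliography}
\end{document}
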